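\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\df}{\mathrm{def}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[$L^2$-Betti numbers for pro-$p$ groups]{\boldmath $L^2$-Betti numbers for pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every pro-$p$ group $G$ we construct a dimension for finitely generated
$\Z_p[[G]]$-modules which extends von Neumann dimension.
It gives $L^2$-Betti numbers $\beta_i(G)$ with the expected properties.
If $G\neq1$ is finitely generated and residually torsion-free virtually abelian,
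then L\"uck approximation holds over $\Q_p$ and $\beta_1(G)$ is an integer.
Such a group virtually fibres over $\Z_p$ if and only if $\beta_1(G)=0$,
and otherwise it virtually maps onto a nonabelian free pro-$p$ group.
We also determine which normal subgroups of pro-$p$ groups of positive deficiency
have no nonabelian free subgroup.
\end{abstract}

\maketitle

The $L^2$-Betti numbers $\beta_i^{(2)}(\pi)$ of a discrete group $\pi$
are the dimensions of its homology modules with coefficients in the group
von Neumann algebra.
They are multiplicative under passage to subgroups of finite index,
they bound the deficiency, and they vanish when $\pi$ has an infinite amenable
normal subgroup \cite{CG}.
If $\pi$ is residually finite and has a classifying space with finite skeleta,
they are limits of normalized rational Betti numbers of finite covers.
(See Chapter 13 of \cite{Lu}.)
Under residual hypotheses the first of them carries much structural information.
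A nontrivial finitely generated RFRS group virtually maps onto $\Z$ with finitely
generated kernel exactly when $\beta_1^{(2)}=0$ \cite{Ki},
while a finitely presentable residually-$p$ group with $\beta_1^{(2)}>0$ is large
\cite{La2}.

\medskip
In their study of pro-$p$ groups of positive deficiency,
Hillman and Schmidt \cite{HS} noted the lack of a $p$-adic counterpart to this theory.
There are two obvious candidates, the growth rates of the homology of open subgroups
with coefficients in $\F_p$ and in $\Q_p$.
The first always exists \cite{BLLS}, but it differs from the $L^2$-Betti number
already for right-angled Artin groups \cite{AOS}.
The second behaves well for $p$-adic analytic groups \cite{Ha}.
The underlying approximation problem for modules over general pro-$p$ groups
(see \S11 of \cite{JZ}) has a negative answer, as we shall see.
Our first main result is that coefficients in $\Z/p^k$ avoid both defects.
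For every pro-$p$ group $G$ of type $FP_i$ the iterated limit
\[
\beta_i(G)=\lim_{k\to\infty}\ \lim_{U}\ \frac{\log_p|H_i(U;\Z/p^k)|}{k\,[G:U]}
\]
exists, where $U$ runs through the open subgroups of $G$.
These numbers have the formal properties of $L^2$-Betti numbers,
and agree with them for good pro-$p$ completions (Theorems 2, 4 and 5).
As applications we obtain growth rates for class groups in arbitrary finitely
ramified pro-$p$ towers (Corollary 3), and answer the closing question of \cite{HS}
for pro-$p$ groups of positive deficiency (Corollary 7).

We then turn to a pro-$p$ version of the RFRS condition.
Here the $\beta_i(G)$ are integers and may be computed with coefficients in $\Q_p$
(Theorem 9).
Our second main result (Theorem 14) is that $\beta_1(G)=0$ if and only if $G$
virtually fibres over $\Z_p$, and that if $\beta_1(G)>0$ then $G$ is {\em large},
that is, some open subgroup maps onto a nonabelian free pro-$p$ group.
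Finite presentability is not needed for this.

\medskip
Subgroups of pro-$p$ groups are closed unless said to be dense,
and modules over $\Lambda=\Z_p[[G]]$ are compact.
Coefficients are in $\F_p$ when none are shown, and $h^i(G)=\dim H^i(G)$.
Thus $G$ is of type $FP_n$ if $h^i(G)$ is finite for $i\leq n$,
and $\df(G)=h^1(G)-h^2(G)$.
We write $X_U$ for the coinvariants of $U$ on $X$.

If $Y$ is a finitely generated $\Z_p$-module and $k\geq1$, let
\[
m_k(Y)=\dim_{\F_p}p^{k-1}Y/p^kY,\qquad
w_k(Y)=\sum_{j=1}^k(p+1)^{k-j}m_j(Y).
\]
Then $m_k(Y)$ counts the cyclic summands of $Y$ of order at least $p^k$,
the infinite ones included.
If $Y'$ is the quotient of $Y$ by a submodule with $e$ generators then
\begin{equation}\label{gen}
m_k(Y')\leq m_k(Y)\leq m_k(Y')+e.
\end{equation}
For $k>1$ the ratios $m_k(X_U)/[G:U]$ may increase as $U$ shrinks.
The weights in $w_k$ are chosen to compensate for this.

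\begin{lemma}
Let $C$ be a group of order $p$ and $Y$ a finitely generated $\Z_p[C]$-module.
Then $w_k(Y)\leq p\,w_k(Y_C)$ for all $k$.
\end{lemma}

\begin{proof}
Put $\sigma_k=p\,w_k(Y_C)-w_k(Y)$ and $\sigma_0=0$.
We shall find a submodule $S_k$ of $Y$, generated by at most $\sigma_k$ elements,
such that the layers $p^{j-1}(Y/S_k)/p^j(Y/S_k)$ are free $\F_p[C]$-modules for
$1\leq j\leq k$.
This shows in particular that $\sigma_k\geq0$.

Let $S_0=0$. Suppose that $S_{k-1}$ has been found, and let $Y'=Y/S_{k-1}$.
Then $H_1(C;Y'/p^{k-1}Y')=0$, and so $(p^{k-1}Y')_C\cong p^{k-1}(Y'_C)$.
Hence $P=p^{k-1}Y'/p^kY'$ is a direct sum of $\dim P_C=m_k(Y'_C)$ cyclic
$\F_p[C]$-modules.
Those which are not free have dimension less than $p$.
By \eqref{gen} their number is at most
\[
p\,m_k(Y'_C)-m_k(Y')\leq p\,m_k(Y_C)-m_k(Y)+p\,\sigma_{k-1}=\sigma_k-\sigma_{k-1}.
\]
Lift their generators to $p^{k-1}Y$ and adjoin the lifts to $S_{k-1}$.
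This makes the $k$th layer free and leaves the earlier layers unchanged.
\end{proof}

\begin{theorem}
Let $G$ be any pro-$p$ group and $X$ a finitely generated $\Lambda$-module.
Then the limits
\[
\mu_k(X)=\lim_U\frac{m_k(X_U)}{[G:U]}\qquad\text{and}\qquad
\dim_GX=\lim_{k\to\infty}\mu_k(X)
\]
exist. The function $\dim_G$ is additive on direct sums, $\dim_G\Lambda=1$, and
$\dim_GX''\leq\dim_GX\leq\dim_GX'+\dim_GX''$ whenever $X'\to X\to X''\to0$ is exact.
\end{theorem}

\begin{proof}
Any two open subgroups $U'\leq U$ are joined by a chain in which each term is
normal of index $p$ in the next.
By Lemma 1 the ratio $w_k(X_U)/[G:U]$ does not increase as $U$ shrinks.
It therefore converges to its infimum, which we call $\omega_k(X)$.
Since $m_k=w_k-(p+1)w_{k-1}$, the limit $\mu_k(X)$ exists.
The $\mu_k(X)$ are non-increasing in $k$, so they converge, and their averages
have the same limit. Thus
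\[
\dim_GX=\lim_{k\to\infty}\lim_U\frac{\log_p|X_U/p^kX_U|}{k\,[G:U]},
\]
and the remaining assertions follow from the right exactness of
$X\mapsto X_U/p^kX_U$.
\end{proof}

The order of the limits matters.
Let $G=\prod_{j\geq1}(B_j\times B_j')$, where $B_j$ and $B_j'$ are elementary
abelian of order $p^{j+1}$.
Let $\nu_j$ and $\nu_j'$ be the sums of their elements, and put
$f=\sum_j(p^{j+1}-\nu_j)\nu_j'$ and $X=\Lambda/f\Lambda$.
A character $\chi$ of $G$ has $\chi(f)\neq0$ if and only if, for some $j$,
it is nontrivial on $B_j$ and trivial on $B_j'$.
Hence $\rank_{\Z_p}X_U/[G:U]$ is at most $p^{-j-1}$ if $U$ is the product of the
factors after $B_j$, and is at least $1/2$ if $U$ is the product of those after
$B_j'$.
We may identify $G$ with the base of the two-generator pro-$p$ group
$\F_p[[\Z_p]]\rtimes\Z_p$ in such a way that these subgroups are ideals.
Inducing $X$ then shows that approximation over $\Q_p$ fails for that group also.

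\begin{cor}
Let $L$ be a pro-$p$ Galois extension of a number field $K$, unramified outside a
finite set $S$ of places.
Then for each $k$ the $p^k$-rank of the class group of $M$, divided by $[M:K]$,
converges as $M$ runs through the finite subextensions of $L/K$.
\end{cor}

\begin{proof}
Let $G=\mathrm{Gal}(L/K)$, and let $H$ be the Galois group of the maximal pro-$p$
extension of $K$ unramified outside $S$. It is finitely generated.
Choose an inertia group $T_v\leq H$ for each $v\in S$.
Let $P=\Lambda\widehat\otimes_HI(H)$ and $P_v=\Lambda\widehat\otimes_{T_v}I(T_v)$,
where $I(-)$ is the augmentation ideal over $\Z_p$.
There are natural maps $\iota_v:P_v\to P$ and $\partial_v:P_v\to\Lambda$.
Let $X$ be the quotient of $P\oplus\bigoplus_{v\in S}\Lambda e_v$ by the relations
$\iota_v(x)=\partial_v(x)e_v$.

Let $U=\mathrm{Gal}(L/M)$ have index $n$ and preimage $\widetilde U$ in $H$.
By Shapiro's Lemma $P_U\cong\widetilde U^{ab}\oplus\Z_p^{n-1}$,
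and the kernel of $(P_v)_U\to\Lambda_U$ maps onto the subgroup of
$\widetilde U^{ab}$ generated by the inertia groups above $v$.
The cokernel of $(P_v)_U\to\Lambda_U$ is free of rank $n_v=|U\backslash G/T_v|$.
Class field theory now gives
$X_U\cong(Cl(M)\otimes\Z_p)\oplus\Z_p^{n-1+\sum n_v}$.
The ratios $n_v/n$ do not increase as $U$ shrinks, so the result follows from
Theorem 2.
\end{proof}

Suppose that $G$ is of type $FP_i$.
Let $F_*$ be a minimal free resolution of $\Z_p$ over $\Lambda$, and let $X_i$ be
the cokernel of $F_{i+1}\to F_i$.
For each open subgroup $U$ there is an exact sequence
\begin{equation}\label{four}
0\to H_i(U;\Z/p^k)\to (X_i)_U/p^k\to (F_{i-1})_U/p^k\to (X_{i-1})_U/p^k\to0.
\end{equation}
By Theorem 2 the limits defining $\beta_i(G)$ exist, and
\[
\beta_i(G)=\dim_GX_i+\dim_GX_{i-1}-h^{i-1}(G).
\]
The case $k=1$ shows also that $h^i(U)/[G:U]$ decreases to a limit
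$\bar\beta_i(G)$, the mod $p$ homology gradient.
Filtering $\Z/p^k$ by copies of $\F_p$ gives $0\leq\beta_i(G)\leq\bar\beta_i(G)$.

\begin{theorem}
The following hold whenever the terms are defined.
\begin{enumerate}[\rm(i)]
\item $\beta_0(G)=1/|G|$, and $\beta_i(U)=[G:U]\beta_i(G)$ if $U$ is open.
\item $\df(G)-1\leq\beta_1(G)-\beta_0(G)-\beta_2(G)$.
If $cd\ G<\infty$ then $\chi(G)=\sum(-1)^i\beta_i(G)$.
\item If $G$ is a Poincar\'e duality group of dimension $n$ then
$\beta_i(G)=\beta_{n-i}(G)$.
\item If $\pi$ is a finitely generated dense subgroup of $G$ and $Y$ is a finitely
presented $\Z\pi$-module, then $\dim_G(\Lambda\otimes_{\Z\pi}Y)$ is the
von Neumann dimension of $\mathcal N(\pi)\otimes_{\Z\pi}Y$.
If moreover $\pi$ has a classifying space with finite skeleta and
$H^*(G)\to H^*(\pi;\F_p)$ is bijective, then $\beta_i(G)=\beta_i^{(2)}(\pi)$ for
all $i$.
\end{enumerate}
\end{theorem}

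\begin{proof}
Part (i) is clear from the definition.
Part (ii) follows on counting lengths in the complexes $(F_*)_U/p^k$.
For (iii), note that $H^i(U;\Z/p^k)\cong H_{n-i}(U;\Z/p^k)$ as soon as the
orientation character is trivial modulo $p^k$ on $U$.

For (iv), let $X=\Lambda\otimes_{\Z\pi}Y$ and let $U$ be normal of index $n$.
Then $X_U$ is presented by an integer matrix with $O(n)$ rows, of uniformly
bounded length.
The order of its torsion subgroup divides a nonzero minor, and so is at most
$p^{cn}$ for some constant $c$, by Hadamard's inequality. Hence
\[
0\leq m_k(X_U)-\rank_{\Z_p}X_U\leq cn/k.
\]
By L\"uck's theorem (Chapter 13 of \cite{Lu}), $\rank_{\Z_p}X_U/n$ tends to the
von Neumann dimension along any chain of such $U$ with trivial intersection.
This proves the first assertion.
Under the further hypothesis $H_i(U;\Z/p^k)\cong H_i(\pi\cap U;\Z/p^k)$,
by Shapiro's Lemma and induction on the length of the coefficient module.
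Thus \eqref{four} holds with $F_*$ induced from a free resolution of finite type
over $\Z\pi$, and the second assertion follows from the first.
\end{proof}

We shall use Zelmanov's theorem \cite{Ze} that a finitely presentable pro-$p$ group
with $h^1>1$ and $h^2<(h^1)^2/4$ has a nonabelian free pro-$p$ subgroup.
Part (iii) of the next result is known (see \cite{GGK}).

\begin{theorem}
Let $N$ be an infinite normal subgroup of a finitely generated pro-$p$ group $G$.
\begin{enumerate}[\rm(i)]
\item If $G$ is of type $FP_i$ and $N$ is soluble then
$\beta_i(G)=\bar\beta_i(G)=0$.
\item If $G$ is finitely presentable and $N$ has no nonabelian free pro-$p$
subgroup then $\beta_1(G)=\bar\beta_1(G)=0$.
\item If $N$ is finitely generated and of infinite index then
$\beta_1(G)=\bar\beta_1(G)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $U$ run through the open normal subgroups of $G$, and let $n=[G:U]$.

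(i) We may assume that $N$ is abelian, after intersecting the last infinite term
of its derived series with a small open normal subgroup of $G$.
Let $A=N/(N\cap U)$ and let $I$ be the augmentation ideal of
$\F_p[A]\cong\F_p[x_1,\dots,x_e]/(x_1^{q_1},\dots,x_e^{q_e})$, where $q_j>1$.
Since $N$ acts trivially on $N\cap U$ and on $U/(N\cap U)$,
the Hochschild-Serre spectral sequence gives $I^{i+1}H_i(U)=0$.
Consideration of leading terms shows that each ideal of $\F_p[A]$ has at most $a$
generators, where $a$ is the largest size of a set of nonzero monomials none of
which divides another.
Now $H_i(U)$ is a subquotient of a free $\F_p[A]$-module of rank $h^i(G)n/|A|$.
Hence $h^i(U)\leq(i+1)h^i(G)\,na/|A|$.
Clearly $a/|A|\leq1/\max q_j$.
Applying Sperner's theorem to each choice of two exponents for every variable,
and averaging, gives $a/|A|\leq2^{-e}\binom{e}{\lfloor e/2\rfloor}$.
Thus $a/|A|\to0$ as $|A|\to\infty$.

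(ii) The group $U/(N\cap U)$ has $e\leq h^1(G)[G:NU]=o(n)$ generators.
Let $U'$ be the quotient of $U$ by the normal closure of lifts of these.
Then $N\cap U$ maps onto $U'$, while $h^1(U')\geq\bar\beta_1(G)n-e$ and
$h^2(U')\leq h^2(G)n+e$.
If $\bar\beta_1(G)>0$ and $U$ is small then $U'$ has a nonabelian free subgroup,
by Zelmanov's theorem. This would lift to $N$.

(iii) Here $h^1(U)\leq h^1(N)[N:N\cap U]+h^1(G)[G:NU]=o(n)$.
\end{proof}

\begin{lemma}
Let $G$ be finitely presentable, with $cd\ G\leq2$ and $\bar\beta_2(G)=0$.
Then every nontrivial finitely generated subgroup $H$ of $G$ is finitely
presentable, and $\df(H)\geq1$.
\end{lemma}

\begin{proof}
Let $d=h^1(H)$ and let $e\leq h^2(H)$ be finite.
Choose an open subgroup $V\geq H$ such that $H_2(H)\to H_2(V)$ has rank at least $e$.
Let $P_*$ and $P'_*$ be minimal free resolutions of $\F_p$ over $\F_p[[H]]$ and
$\F_p[[V]]$.
Then $P_2$ has a free summand $P$ of rank $e$ such that the comparison map embeds
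$\F_p[[V]]\otimes_HP$ as a direct summand of $P_2'$.
Let $U$ be open and normal of index $n$ in $V$.
Since $P'_3=0$, the kernel of $\F_p[V/U]\otimes_HP\to\F_p[V/U]\otimes_HP_1$
embeds in $H_2(U)$.
The image lies in the space of $1$-cycles, which has dimension $(d-1)n+[V:HU]$.
As $H$ is infinite, $(e-d+1)n\leq h^2(U)+[V:HU]=o(n)$. Hence $e\leq d-1$.
\end{proof}

\begin{cor}
Let $G$ be a finitely presentable pro-$p$ group with $\df(G)\geq1$,
and let $N\neq1$ be a normal subgroup with no nonabelian free pro-$p$ subgroup.
Then $\df(G)=1$ and $cd\ G\leq2$.
Either $N\cong\Z_p$ and $G/N$ is virtually free, or $N$ is open and $G$ is soluble
and $p$-adic analytic of dimension at most $2$.
\end{cor}

\begin{proof}
A group of positive deficiency has no nontrivial finite normal subgroup
(Theorem 2 of \cite{HS}), so $\bar\beta_1(G)=0$ by Theorem 5.
The ratio $(1-\df(U))/[G:U]$ is at most $0$ for $U=G$, does not increase as $U$
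shrinks, and tends to $\bar\beta_2(G)\geq0$.
Thus $\bar\beta_2(G)=0$ and every open subgroup has deficiency $1$.
Hence $cd\ G\leq2$, by Theorem 3.3.16 of \cite{NSW}.

Lemma 6 and Zelmanov's theorem show that each finitely generated subgroup of $N$
has at most two generators. The same is then true of $N$.
If $N$ has infinite index then it is free and $G/N$ is virtually free,
by Theorem 4 of \cite{HS}, and so $N\cong\Z_p$.
If $N$ is open we may take $N=G$.
Then $G$ has finite rank, so it is analytic of dimension $cd\ G\leq2$,
and hence soluble.
\end{proof}

\medskip
We shall say that a finitely generated pro-$p$ group is {\em RFRS} if its
torsion-free virtually abelian quotients separate its elements.
This includes the literal analogue of Agol's condition \cite{Ag}, which asks for
open normal subgroups $G=G_0\geq G_1\geq\cdots$ with trivial intersection such that
$G_{j+1}$ contains the kernel $K_j$ of the maximal torsion-free abelian quotient of
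$G_j$.
(Each $G/K_j$ is then torsion-free, by induction.)
Free pro-$p$ groups of finite rank and pro-$p$ completions of orientable surface
groups are examples, and the class is closed under finite direct products and
finitely generated subgroups.

\begin{lemma}
Let $A\cong\Z_p^r$ and let $X$ be a finitely generated module over $R=\Z_p[[A]]$.
Then $\mu_k(X)$ is the rank of $p^{k-1}X/p^kX$ over $\F_p[[A]]$, and
$\dim_AX=\rank_RX\leq\rank_{\Z_p}X_A$.
If $r\geq1$ and finitely many such modules are given, there is a subgroup $B$ with
$A/B\cong\Z_p$ such that each $X_B/pX_B$ has rank $\mu_1(X)$ over $\F_p[[A/B]]$.
\end{lemma}

\begin{proof}
The localization of $R$ at $(p)$ is a discrete valuation ring, over which $X$
becomes isomorphic to some $X'=R^\rho\oplus\bigoplus_jR/p^{a_j}R$.
So there are maps in both directions between $X$ and $X'$ whose cokernels are
killed by some $f\notin pR$.
Counting monomials not divisible by the leading term of $f$ shows that
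$\F_p[[x_1,\dots,x_r]]/(f,x_1^q,\dots,x_r^q)$ has dimension $O(q^{r-1})$.
Hence $\mu_k(X)=\mu_k(X')$, by \eqref{gen}, which gives the equalities.
The inequality holds because the rank of a presentation matrix cannot rise under
specialization.

For the last assertion it suffices that a given nonzero element of $\F_p[[A]]$,
a product of minors, should survive in $\F_p[[A/B]]$.
If $r\geq2$ then the direct factors $\langle g\rangle\cong\Z_p$ of $A$ give
infinitely many non-associate primes $g-1$, and only finitely many of these divide
the element. We conclude by induction on $r$.
\end{proof}

\begin{theorem}
Let $G$ be RFRS and let $X$ be a finitely generated $\Lambda$-module.
Then the $\mu_k(X)$ and $\dim_GX$ are integers, and
\[
\dim_GX=\lim_U\frac{\rank_{\Z_p}X_U}{[G:U]}.
\]
In particular, if $G$ is of type $FP_i$ then $\dim H_i(U;\Q_p)/[G:U]$ converges to
the integer $\beta_i(G)$.
\end{theorem}

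\begin{proof}
Let $\mathcal K$ be the set of normal subgroups $K$ such that $Q=G/K$ is
torsion-free and virtually abelian.
It is closed under finite intersections, so every open subgroup contains a member.
Let $A$ be an open normal abelian subgroup of such a $Q$.
The ring $\F_p[[Q]]$ is a domain, since $Q$ is torsion-free and $p$-adic analytic
(Theorem C of \cite{AB}).
On inverting the nonzero $Q$-invariant elements of $\F_p[[A]]$ we get a skew field,
of dimension $[Q:A]$ over the field of fractions of $\F_p[[A]]$.
Thus the $\F_p[[A]]$-rank of a finitely generated $\F_p[[Q]]$-module is divisible
by $[Q:A]$.
By Lemma 8 the invariants $\mu_k^K$ and $\omega_k^K$ of the $\Z_p[[Q]]$-module
$X_K$ are integers.

The $\omega_k^K$ do not increase as $K$ shrinks, and their infimum is
$\omega_k(X)$.
Hence $\omega_k^K=\omega_k(X)$ for $K$ small, and the $\mu_k(X)$ are integers.
Let $\rho=\dim_GX$, and choose $l$ with $\mu_l(X)=\rho$.
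Choose $K$ such that $\omega_k^K=\omega_k(X)$ for $k\leq l$.
If these equalities hold up to some $k\geq l$, then
$\omega^K_{k+1}\geq\omega_{k+1}(X)$ gives
$\mu^K_{k+1}\geq\rho=\mu_k^K\geq\mu_{k+1}^K$.
So they hold for all $k$.

Now let $U$ be any open subgroup whose image in $G/K$ is abelian, and let
$V=U\cap K$.
The infimum of $w_k(X_{U'})/[G:U']$ over open subgroups $V\leq U'\leq U$ lies
between $\omega_k(X)$ and $\omega_k^K$, for every $k$.
Hence $\dim_{U/V}X_V=\rho[G:U]$, and Lemma 8 gives
\[
\rho[G:U]\leq\rank_{\Z_p}X_U\leq m_l(X_U).
\]
Since $m_l(X_U)/[G:U]\to\rho$, the limit formula follows.
The last assertion follows from the analogue of \eqref{four} over $\Q_p$.
\end{proof}

\begin{theorem}
Let $G\neq1$ be RFRS and of type $FP_n$.
Then there are an open subgroup $U$ and a normal subgroup $N$ of $U$ such that
$U/N\cong\Z_p$ and $H_i(N)$ has rank $\bar\beta_i(U)$ over $\F_p[[U/N]]$ for all
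$i\leq n$.
Moreover, $G$ virtually maps onto $\Z_p$ with kernel of type $FP_n$ if and only if
$\bar\beta_i(G)=0$ for all $i\leq n$.
\end{theorem}

\begin{proof}
Choose a proper subgroup $K\in\mathcal K$ such that $\mu_1^K=\mu_1$ for each of
$X_0,\dots,X_n$, and let $U/K$ be an open abelian subgroup of $G/K$.
Lemma 8 gives $N$ such that each $(X_i)_N/p$ has rank $[G:U]\mu_1(X_i)$.
The first assertion follows from \eqref{four}, with $N$ in place of $U$ and $k=1$.
These modules $H_i(N)$ are finitely generated, and so are finite if their ranks
are $0$.
Conversely, if an open subgroup $U$ maps onto $\Z_p$ with kernel $N$ of type $FP_n$,
then $h^i(U')\leq h^i(N)+h^{i-1}(N)$ for all open $U'$ between $N$ and $U$.
Hence $\bar\beta_i(G)=0$ for $i\leq n$.
\end{proof}

It remains to treat the case $\bar\beta_1(G)>0$, and for this we need some
conventions.
Let $G=N\rtimes\langle t\rangle$ be a finitely generated pro-$p$ group, with
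$\langle t\rangle\cong\Z_p$.
In the next two proofs all coefficient modules are finite and killed by $p$.
We write $s=t^{p^n}$, where $n$ is large enough for the objects at hand.

If $V$ is open in $N$ and $M$ is a $V$-module, then some open subgroup $V_0$ of $V$
is normal in $G$ and acts trivially on $M$, and $s$ centralizes $N/V_0$.
We may therefore extend $M$ to $V\rtimes\langle s\rangle$ by letting $s$ act
trivially.
Then $H_1(V;M)$ is a finitely generated $\F_p[[s-1]]$-module.
Its torsion submodule $T(V;M)$ is finite and does not depend on $n$.
We write $T(V)$ for $T(V;\F_p)$. This consists of the elements of $H_1(V)$ fixed by
some open subgroup of $G$.

A class in $H^1(V;M)=H_1(V;M^*)^\vee$ is {\em divisible} if it kills $T(V;M^*)$.
The divisible classes form the least subgroup of finite index which is invariant
under some $s$.
Hence $s$-equivariant homomorphisms preserve divisibility, and divisible classes
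lift to divisible classes under $s$-equivariant epimorphisms.
For $\phi\in H^1(V)$ let $E_\phi$ be the corresponding extension of $\F_p$ by $\F_p$.

Let $\mathcal V$ be the least family of open subgroups of $N$ which contains $N$,
and which contains $\mathrm{Ker}(\phi)$ whenever $V\in\mathcal V$ and
$\phi\in H^1(V)$ is divisible.
It is invariant under conjugation in $G$.
It is closed under finite intersections, since restriction preserves divisibility.
Let $K=\bigcap_{V\in\mathcal V}V$.
For $V\in\mathcal V$ the image of $K$ in $H_1(V)$ lies in $T(V)$.
Thus $H_1(V/K)$ has the same rank and the same divisible characters as $H_1(V)$,
and the family attached to $G/K$ is $\{V/K:V\in\mathcal V\}$.

\begin{proposition}
Suppose that $H_1(N)$ has rank $b=\bar\beta_1(G)$ over $\F_p[[t-1]]$.
Then $N/K$ is a free pro-$p$ group, and $G/K$ is finitely presentable, of
deficiency $b+1$.
\end{proposition}

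\begin{proof}
For an $N$-module $M$ let $r(M)$ be $p^{-n}$ times the rank of $H_1(N;M)$ over
$\F_p[[s-1]]$.
This is subadditive on short exact sequences, so $r(M)\leq b\dim M$.
If $V$ is open in $N$ and normal in $G$ then
\[
r(\F_p[N/V])=\lim_{n\to\infty}p^{-n}h^1(V\rtimes\langle s\rangle)\geq b[N:V].
\]
Every module is a quotient of a sum of such modules $\F_p[N/V]$.
Therefore $r(M)=b\dim M$ for all $M$.
By the remarks above the same holds for $G/K$, and so we may assume that $K=1$.

Let $V\in\mathcal V$ and let $\phi\in H^1(V)$ be divisible and nonzero.
A class $\gamma\in H^1(V;M)$ defines an extension of $M^*$ by $\F_p$, whose
connecting map $H_2(V;M^*)\to H_1(V)$ is cap product with $\gamma$, up to sign.
On inducing the extension to $N$ and using the additivity of $r$, we see that the
image of this map lies in $T(V)$.
Hence $\phi\cup\gamma=0$.
It follows that $H^2(V;M)\to H^2(V;M\otimes E_\phi)$ is injective for every $M$,
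and so $H^2(V)\to H^2(V;E_\phi^{\otimes(p-1)})$ is injective.

Let $\phi(g)=1$, and let $e_0,e_1$ be a basis of $E_\phi$ with $ge_1=e_1+e_0$.
Then
\begin{equation}\label{norm}
\sum_{j=0}^{p-1}g^je_1^{\otimes(p-1)}
=\sum_{j=0}^{p-1}(e_1+je_0)^{\otimes(p-1)}=-e_0^{\otimes(p-1)}.
\end{equation}
Thus $\F_p\to E_\phi^{\otimes(p-1)}$ factors through the norm embedding of $\F_p$
in $\F_p[V/\mathrm{Ker}(\phi)]$, and restriction from $H^2(V)$ to
$H^2(\mathrm{Ker}(\phi))$ is injective.
Therefore $H^2(N)$ embeds in $\varinjlim_{\mathcal V}H^2(V)=0$, and $N$ is free.
Finally $h^2(G)=\dim H_1(N)^t$ and $h^1(G)=1+\dim H_1(N)_t$, so $\df(G)=b+1$.
\end{proof}

Each $y\in H_2(U)$ determines a bilinear form
$(\alpha,\gamma)\mapsto(\alpha\cup\gamma)(y)$ on $H^1(U)$.
We call its rank the {\em rank} of $y$.

\begin{lemma}
Suppose that $N$ is free and $K=1$.
Then $G$ has an open subgroup $U$ such that every nonzero $y\in H_2(U)$ has rank
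greater than $5h^2(U)$.
\end{lemma}

\begin{proof}
Since $N$ is free, the functor $T(N;-)$ is left exact and
$\Ext^1(M,-)=H^1(N;\mathrm{Hom}(M,-))$ preserves epimorphisms.
Say that $z\in T(N;M)$ {\em lifts} along an extension $0\to M'\to E\to M\to0$ if it
lies in the image of $T(N;E)$.
Let $B(z,M')\subseteq\Ext^1(M,M')$ be the set of classes along which $z$ lifts.
It is a subgroup, as $T(N;-)$ preserves fibre products.
It is invariant under $s$, as $s$ fixes $z$.
Call $z$ {\em tame} if every $B(z,M')$ has finite index, or equivalently if $z$
lifts along all divisible classes.
Module maps take tame elements to tame elements, since pullbacks of divisible
classes are divisible.

\smallskip
{\em Step 1. If $z\in T(N;M)$ is tame and $E_0$ is an extension of $M$ by $M_0$
with divisible class $\gamma_0$, then $z$ has a tame lift in $T(N;E_0)$.}

List the divisible classes in $\Ext^1(M,\F_p)$ as $\psi_1,\psi_2,\dots$.
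Let $V_1\geq V_2\geq\cdots$ be open normal subgroups of $N$ with trivial
intersection which act trivially on $M_0$, and let $M_0$ have $d$ generators.
For $j\geq1$ put $M_j=\F_p[N/V_j]^{d+j}$.
Map $M_j$ onto $M_{j-1}\oplus\F_p$, using the evident map on the first $d+j-1$
summands and the augmentation on the last.
Choose divisible classes $\gamma_j\in\Ext^1(M,M_j)$ with $\gamma_j$ lifting
$(\gamma_{j-1},\psi_j)$.
They give a tower of extensions $\cdots\to E_1\to E_0$ of $M$.

The module $\varprojlim M_j$ is a product of copies of $\F_p[[N]]$, so
$\varprojlim H_1(N;E_j)$ embeds in $H_1(N;M)$.
The image is killed by every $\psi_j$, and so lies in the finite group $T(N;M)$.
By duality $\varinjlim\Ext^1(E_j,M')$ is finite for $M'=\F_p$, and hence for all
$M'$.

The lifts of $z$ to $T(N;E_j)$ form nonempty finite sets, so we may choose
compatible lifts $z_j$.
If an extension of $E_0$ by $M'$ splits when pulled back to some $E_j$, then $z_0$
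lifts along it.
Thus $B(z_0,M')$ contains the kernel of
$\Ext^1(E_0,M')\to\varinjlim\Ext^1(E_j,M')$, and $z_0$ is tame.

\smallskip
{\em Step 2. The only tame element of $T(N)$ is $0$.}

Let $z\in T(N)$ be tame.
We claim that for each $V\in\mathcal V$ it is the image, under augmentation, of a
tame element of $T(N;\F_p[N/V])$.
Suppose that this holds for $V$, and let $V'$ be the kernel of a nonzero divisible
$\phi\in H^1(V)$.
For any $V$-module $P$, the class of $\Ind_V^N(P\otimes E_\phi)$ as an extension of
$\Ind_V^NP$ by itself depends additively and $s$-equivariantly on $\phi$.
It is therefore divisible.
Applying Step 1 $p-1$ times gives a tame lift with coefficients in
$\Ind_V^NE_\phi^{\otimes(p-1)}$.
By the dual of \eqref{norm}, the projection $E_\phi^{\otimes(p-1)}\to\F_p$ factors
through the augmentation of $\F_p[V/V']$.
This proves the claim for $V'$.
Thus $z$ lies in the image of $H_1(V)\to H_1(N)$ for all $V\in\mathcal V$.
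Since $K=1$, we have $z=0$.

\smallskip
{\em Step 3. There is an open subgroup $V$ of $N$, normal in $G$, such that for
each nonzero $y\in T(V)$ the subgroup
\[
B_y=\{\phi\in H^1(V): y\text{ lies in the image of }T(V;E_\phi)\}
\]
has infinite index in $H^1(V)$.}

By Step 2, each of the finitely many nonzero $z\in T(N)$ fails to lift along a
divisible class in some $\Ext^1(\F_p,M')$.
Choose $V$ to act trivially on these modules $M'$.
They are then quotients of sums of copies of $\F_p[N/V]$, and it follows that
$B(z,\F_p[N/V])$ has infinite index for each nonzero $z$.

The $y\in T(V)$ for which $B_y$ has finite index form a subspace invariant under
the $p$-group $N/V$.
If it is nonzero then it contains a nonzero fixed vector $y$.
The action of $N/V$ on $T(V)=T(N;\F_p[N/V])$ comes from right multiplication on the
coefficients.
By left exactness, $y$ is the image of some $z\in T(N)$ under the norm embedding
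$\F_p\to\F_p[N/V]$.
If $\phi\in B_y$ then $z$ lifts along the pullback of $\Ind_V^NE_\phi$ by this
embedding.
That pullback represents the image of $\phi$ under Shapiro's isomorphism
$H^1(V)\cong\Ext^1(\F_p,\F_p[N/V])$.
So $B(z,\F_p[N/V])$ has finite index, which is a contradiction.

\smallskip
To finish, let $U=V\rtimes\langle s\rangle$.
Since $V$ is free, $H_2(U;M)=H_1(V;M)^s$ for every $M$.
In particular $H_2(U)=T(V)$ for all large $n$.
Extend each $\phi\in H^1(V)^s$ to $U$ by setting $\phi(s)=0$.
If $y\cap\phi=0$ in $H_1(U)$, then $y$ lifts to
$H_2(U;E_\phi)\subseteq T(V;E_\phi)$, and so $\phi\in B_y$.
Hence the rank of $y$ is at least the codimension of $B_y\cap H^1(V)^s$ in
$H^1(V)^s$.
As $H^1(V)$ is the union of the spaces $H^1(V)^s$, this tends to infinity with $n$
for each $y\neq0$, while $h^2(U)$ remains constant.
\end{proof}

\begin{lemma}
Let $U$ be a finitely presentable pro-$p$ group with $c=h^2(U)>0$.
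If every nonzero $y\in H_2(U)$ has rank greater than $5c$, then $U$ maps onto a
free pro-$p$ group of rank $2$.
\end{lemma}

\begin{proof}
Let $W\subseteq H^1(U)$ be a subspace of codimension at most $2c$.
Each nonzero $y$ has rank greater than $c$ on $W$, so the radicals of these
$p^c-1$ forms do not cover $W$.
Any $\alpha\in W$ outside them satisfies $\alpha\cup W=H^2(U)$.

Since $H^2(U;\Z_p)/p$ embeds in $H^2(U)$, the image $W_0$ of $H^1(U;\Z_p)$ in
$H^1(U)$ has codimension at most $c$.
Choose $\alpha_1\in W_0$ with $\alpha_1\cup W_0=H^2(U)$.
Let $W_1=\{\eta\in W_0:\alpha_1\cup\eta=0\}$, and choose $\alpha_2\in W_1$ with
$\alpha_2\cup W_1=H^2(U)$.
Then $\eta\mapsto(\alpha_1\cup\eta,\alpha_2\cup\eta)$ maps $W_0$ onto $H^2(U)^2$,
so $\alpha_1$ and $\alpha_2$ are linearly independent.
Lift them to classes with coefficients in $\Z_p$, denoted by the same letters.
By Nakayama's Lemma the map
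\begin{equation}\label{onto}
H^1(U;\Z_p)\to H^2(U;\Z_p)^2,\qquad
\eta\mapsto(\alpha_1\cup\eta,\alpha_2\cup\eta)
\end{equation}
is onto.
As $\alpha_1\cup\alpha_2$ is divisible by $p$, we may alter $\alpha_2$ by a
multiple of $p$ so that $\alpha_1\cup\alpha_2=0$.

Let $F$ be the free pro-$p$ group on $x_1,x_2$, with lower central series
$\gamma_jF$. The quotients $L_j=\gamma_jF/\gamma_{j+1}F$ are free $\Z_p$-modules.
The pair $(\alpha_1,\alpha_2)$ is an epimorphism $f_1:U\to F/\gamma_2F$.
It lifts to $F/\gamma_3F$, because $\alpha_1\cup\alpha_2=0$.
Suppose that $f_j:U\to F/\gamma_{j+1}F$ lifts $f_1$, where $j\geq2$.
The obstruction to lifting $f_j$ one step further lies in
$H^2(U;\Z_p)\otimes L_{j+1}$.
Multiplying $f_j$ by the central homomorphism $\eta\otimes u$, with
$\eta\in H^1(U;\Z_p)$ and $u\in L_j$, changes the obstruction by
\[
\pm\big((\alpha_1\cup\eta)\otimes[x_1,u]+(\alpha_2\cup\eta)\otimes[x_2,u]\big),
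\]
as one sees by multiplying a continuous lift of $f_j$ by $\tilde u^{\eta(-)}$,
for a lift $\tilde u$ of $u$.
Since $L_{j+1}=[x_1,L_j]+[x_2,L_j]$ and \eqref{onto} is onto, the obstruction can be
removed without changing $f_j$ modulo $\gamma_jF$.
In the limit we obtain a homomorphism $U\to F$ which lifts $f_1$, and which is
therefore onto.
\end{proof}

\begin{theorem}
Let $G\neq1$ be a finitely generated RFRS pro-$p$ group.
Then $\beta_1(G)=\bar\beta_1(G)$, and some open subgroup $U$ has a
free-by-$\Z_p$ quotient of deficiency $\beta_1(U)+1$.
The group $G$ virtually maps onto $\Z_p$ with finitely generated kernel if and only
if $\beta_1(G)=0$.
If $\beta_1(G)>0$ then $G$ is large.
\end{theorem}

\begin{proof}
Theorem 10 and Proposition 11 apply to every open subgroup of $G$.
So there are arbitrarily small open subgroups $U$ with a free-by-$\Z_p$ quotient
$U/K$ of deficiency $\bar\beta_1(U)+1$.
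For these, $U^{ab}$ has rank greater than $[G:U]\bar\beta_1(G)$.
Hence $\beta_1(G)\geq\bar\beta_1(G)$, and equality holds.
The fibring criterion is now the case $n=1$ of Theorem 10.

Suppose that $\beta_1(G)>0$, and let $U'$ be the open subgroup of $U/K$ given by
Lemma 12.
If $h^2(U')=0$ then $U'$ is free, and it is nonabelian since $\df(U/K)\geq2$.
Otherwise Lemma 13 applies to $U'$.
\end{proof}

\medskip
The case $k=1$ of Theorem 2 is in \cite{BLLS} and \cite{JZ}.
For $p$-adic analytic groups, the rank and the $\mu$-invariant of a module are
available from the structure theory of the Iwasawa algebra \cite{Ha,Ve}.
When $G=\Z_p$, Lemma 8 shows that $\sum_k(\mu_k(X)-\dim_GX)$ is Iwasawa's
$\mu$-invariant.
Rank functions are related to class numbers in $\Z_p$-extensions in \cite{So},
and Hajir and Maire \cite{HM} have studied the invariant factors of class groups in
more general towers.
The integrality of $\mu_1$ for finitely presented modules was known for residually
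torsion-free analytic groups \cite{JSh} and for finitely generated torsion-free
virtually free-by-$\Z_p$ groups \cite{JSo}.

\medskip
Theorems 4(ii) and 5(i) contain Nakamura's pro-$p$ Gottlieb Theorem \cite{Na}.
The observation that linear growth of $h^1$ leads to the Golod-Shafarevich
inequality, used in Theorem 5(ii), is due to Lackenby \cite{La1}.
Lemma 6 is modelled on the use of the second $L^2$-Betti number by Jaikin-Zapirain
and Linton \cite{JL}.
Theorem 10 is a pro-$p$ analogue of the theorems of Kielak \cite{Ki} and Fisher
\cite{Fi}, and the subgroup $K$ of Proposition 11 was suggested by the torsion-free
derived series of \cite{CH}.

\medskip
Neither half of Theorem 14 holds for all finitely generated pro-$p$ groups.
Open pro-$p$ subgroups of $SL_2(\Z_p)$ have $\beta_1=0$ and do not virtually map
onto $\Z_p$.
The completion of the torsion group of \cite{SP} has $\bar\beta_1>0$ and is not
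large.
Is every finitely presentable pro-$p$ group with $\beta_1>0$ large?

\vskip1cm

\begin{thebibliography}{BLLS}

\bibitem[Ag]{Ag} Agol, I. Criteria for virtual fibering,
J. Topol. 1 (2008), 269--284.

\bibitem[AB]{AB} Ardakov, K. and Brown, K. A. Primeness, semiprimeness and
localisation in Iwasawa algebras, Trans. Amer. Math. Soc. 359 (2007), 1499--1515.

\bibitem[AOS]{AOS} Avramidi, G., Okun, B. and Schreve, K. Mod $p$ and torsion
homology growth in nonpositive curvature, Invent. Math. 226 (2021), 711--723.

\bibitem[BLLS]{BLLS} Bergeron, N., Linnell, P., L\"uck, W. and Sauer, R.
On the growth of Betti numbers in $p$-adic analytic towers,
Groups Geom. Dyn. 8 (2014), 311--329.

\bibitem[CG]{CG} Cheeger, J. and Gromov, M. $L_2$-cohomology and group cohomology,
Topology 25 (1986), 189--215.

\bibitem[CH]{CH} Cochran, T. and Harvey, S. Homology and derived series of groups,
Geom. Topol. 9 (2005), 2159--2191.

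\bibitem[Fi]{Fi} Fisher, S. P. Improved algebraic fibrings, arXiv:2112.00397.

\bibitem[GGK]{GGK} Garaialde Oca\~na, O., Garrido, A. and Klopsch, B.
Pro-$p$ groups of positive rank gradient and Hausdorff dimension, arXiv:1901.03101.

\bibitem[HM]{HM} Hajir, F. and Maire, C. On the invariant factors of class groups
in towers of number fields, Canad. J. Math. 70 (2018), 142--172.

\bibitem[Ha]{Ha} Harris, M. $p$-adic representations arising from descent on
abelian varieties, Compositio Math. 39 (1979), 177--245.
Correction, ibid. 121 (2000), 105--108.

\bibitem[HS]{HS} Hillman, J. A. and Schmidt, A. Pro-$p$ groups of positive
deficiency, Bull. London Math. Soc. 40 (2008), 1065--1069.

\bibitem[JZ]{JZ} Jaikin-Zapirain, A. $L^2$-Betti numbers and their analogues in
positive characteristic, in {\em Groups St Andrews 2017 in Birmingham},
Cambridge University Press, Cambridge 2019, 346--405.

\bibitem[JL]{JL} Jaikin-Zapirain, A. and Linton, M. On the coherence of
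one-relator groups and their group algebras, Ann. of Math. 201 (2025), 909--959.

\bibitem[JSh]{JSh} Jaikin-Zapirain, A. and Shusterman, M. The Hanna Neumann
conjecture for Demushkin groups, Adv. Math. 349 (2019), 1--28.

\bibitem[JSo]{JSo} Jaikin-Zapirain, A. and Souza, H. Sylvester domains and pro-$p$
groups, arXiv:2402.14130.

\bibitem[Ki]{Ki} Kielak, D. Residually finite rationally solvable groups and
virtual fibring, J. Amer. Math. Soc. 33 (2020), 451--486.

\bibitem[La1]{La1} Lackenby, M. Large groups, property $(\tau)$ and the homology
growth of subgroups, Math. Proc. Cambridge Philos. Soc. 146 (2009), 625--648.

\bibitem[La2]{La2} Lackenby, M. Detecting large groups,
J. Algebra 324 (2010), 2636--2657.

\bibitem[Lue]{Lu} L\"uck, W. {\em $L^2$-Invariants: Theory and Applications to
Geometry and $K$-Theory}, Springer-Verlag, Berlin 2002.

\bibitem[Na]{Na} Nakamura, H. On the pro-$p$ Gottlieb Theorem,
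Proc. Japan Acad. Math. Sci. 68 (1992), 279--282.

\bibitem[NSW]{NSW} Neukirch, J., Schmidt, A. and Wingberg, K.
{\em Cohomology of Number Fields}, 2nd ed., Springer-Verlag, Berlin 2008.

\bibitem[SP]{SP} Schlage-Puchta, J.-C. A $p$-group with positive rank gradient,
J. Group Theory 15 (2012), 261--270.

\bibitem[So]{So} Souza, I. Rank functions, $\Z_p$-extensions and class numbers,
arXiv:2610.37490.

\bibitem[Ve]{Ve} Venjakob, O. On the structure theory of the Iwasawa algebra of a
$p$-adic Lie group, J. Eur. Math. Soc. 4 (2002), 271--311.

\bibitem[Ze]{Ze} Zelmanov, E. On groups satisfying the Golod-Shafarevich condition,
in {\em New Horizons in pro-$p$ Groups}, Birkh\"auser, Boston 2000, 223--232.

\end{thebibliography}
\end{document}
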